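# Removing Adjacent Crossings: A Robust Strong Hanani–Tutte Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph drawn in the plane with $k$ pairs of independent edges crossing oddly can be redrawn with $k^{1+o(1)}$ crossings, however often its adjacent edges cross. The previous bound was quadratic, even when $k$ counts all crossings of independent edges. Thus, ignoring adjacent crossings changes the crossing number by at most a subpolynomial factor. We also show that on the projective plane, ignoring them can strictly decrease the crossing number.

## 1 Introduction

Two edges of a graph are *adjacent* if they have a common vertex, and *independent* otherwise. The *independent crossing number* $\mathrm{cr}_-(G)$ is the least number of crossings of independent edges in a drawing of $G$ in the plane. The *independent odd crossing number* $\mathrm{iocr}(G)$ is the least number of independent pairs that cross an odd number of times. Clearly $\mathrm{iocr}(G)\le \mathrm{cr}_-(G)\le \mathrm{cr}(G)$.

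By the strong Hanani–Tutte theorem [Tut70], $\mathrm{iocr}(G)=0$ implies $\mathrm{cr}(G)=0$. Pelsmajer, Schaefer and Štefankovič gave a quantitative version.

**Theorem 1** ([PSS10]). *Every graph $G$ satisfies $\mathrm{cr}(G)\le\binom{2\,\mathrm{iocr}(G)}{2}$.*

To our knowledge, no subquadratic bound was known, even with $\mathrm{cr}_-$ in place of $\mathrm{iocr}$. We determine the optimal exponent.

**Theorem 2.** *Suppose that $G$ has a drawing in the plane in which $k$ pairs of independent edges cross oddly, and let $N=\max(2k,16)$. Then $G$ has a drawing with at most*
$$k\cdot 2^{O(\sqrt{\log N\log\log N})}$$
*crossings, in which every edge that belongs to none of those $k$ pairs is free of crossings.*

**Corollary 3.** *We have $\mathrm{cr}(G)\le \mathrm{iocr}(G)^{1+o(1)}$, and hence $\mathrm{cr}(G)\le \mathrm{cr}_-(G)^{1+o(1)}$.*

We do not determine the best subpolynomial factor, nor whether $\mathrm{cr}_-=\mathrm{cr}$ in the plane. On the projective plane, we answer the latter question.

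**Theorem 4.** *There is a simple graph that has a drawing on $\mathbb RP^2$ with six crossings of independent edges, but no drawing on $\mathbb RP^2$ with fewer than seven crossings.*

**Adjacent crossings and related results.** Tutte [Tut70] regarded crossings of adjacent edges as trivial. Pach and Tóth [PT00b] introduced the variants of the crossing number that do not count them. They also proved $\mathrm{cr}\le 2\,\mathrm{ocr}^2$, where $\mathrm{ocr}$ counts all odd pairs [PT00a]. It is known that $\mathrm{iocr}$ can be smaller than $\mathrm{ocr}$ [FPSS12], while $\mathrm{iocr}=\mathrm{cr}$ for complete and complete bipartite graphs [SS26].

The subquadratic bounds in the literature charge for adjacent pairs. The bound $\mathrm{cr}=O(\mathrm{pcr}^{3/2})$ of Solé Pi [Sol22] counts every crossing pair. The nearly linear bounds in [KM04, Sol22] contain the sum of squared degrees as an additive term. Corollary 3 has no such term, and it applies to every variant between $\mathrm{iocr}$ and $\mathrm{cr}$.

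**Our approach: separation along random cycles.** When adjacent crossings are free, the order of the edges around a vertex may be useless. For instance, $K_{2,n}$ can be drawn without independent crossings with any rotations whatsoever. We have to find new rotations, consistently at all vertices.

Our approach resembles a step in the proof of the strong Hanani–Tutte theorem on $\mathbb RP^2$ by Colin de Verdière, Kaluža, Paták, Patáková and Tancer [CKPPT16], which builds on [PSS07]. They describe a drawing by data over $\mathbb Z_2$ and split the graph into the inside and the outside of an even cycle. Then they redraw the two sides separately, discarding the parities between them.

We separate along cycles that need not be even. The cycles running along an edge carry a tournament, which records on which side of one another they lie. We pick a random cycle, split the others into its two sides, overwrite all relations between the sides, and recurse. This is the pivoting algorithm of Ailon, Charikar and Newman [ACN08]. It may overwrite far more than $k$ relations. The sorting theorem (Theorem 10) shows that, with the same random choices everywhere, almost all of these changes can be compensated. Tournaments were used earlier for lower bounds in this setting [FK19, SS26].

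**The remainder of the proof.** Our cycles are the fundamental cycles of a spanning tree, supplied by the tree theorem (Theorem 9). The tree is built by repeated clustering as in [AKPW95], with clusters of the kind used in [GRST21]. Inside a cluster we prove a parity version of a routing dichotomy of Chuzhoy and Tan [CT22]. It starts by routing a complete graph at random, as in [KM04].

**Organization of the paper.** Sect. 2 sets up the algebraic language. In Sect. 3 we state the two main tools and reduce the sorting theorem to auxiliary results. Theorem 2 is proved in Sect. 4. Sects. 5–7 contain the postponed proofs, and Sect. 8 proves Theorem 4.

## 2 Drawings and Layouts

Drawings are in general position, and edges do not cross themselves. The graph $G$ is simple. Auxiliary graphs $H=(V,E)$ may have parallel edges but no loops. We identify sets of edges with vectors in $\mathbb Z_2^E$, and a walk with the sum of its edges. The linear map $\partial$ sends an edge $xy$ to $x+y$.

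Logarithms are binary. We fix $N\ge16$ and put $\Lambda=2^{\sqrt{\log N\log\log N}}\ge\log N$. We write $x\lesssim y$ if $x\le\Lambda^c y$ for an absolute constant $c$.

**Forms.** A *form* on $H$ is a bilinear form $X$ on $\mathbb Z_2^E$, and $X^*$ is its transpose. It is *alternating* if it is symmetric with zero diagonal. Its *size* $|X|$ is the number of ordered pairs of edges with $X(e,f)=1$. It *lives on* $O\subseteq E$ if all these pairs lie in $O\times O$.

For a drawing $D$, let $\mathrm{cr}_D$ be the alternating form recording the crossing parities. Let $X_D$ agree with $\mathrm{cr}_D$ on independent pairs and vanish on the others.

**Definition 5.** An alternating form $X$ is *admissible* if the following holds. Let $v_1,\dots,v_5$ be vertices, and for $i<j$ let $\omega_{ij}$ be a walk from $v_i$ to $v_j$. If $\omega_{ij}$ and $\omega_{kl}$ are vertex-disjoint for all 15 pairs with $\{i,j\}\cap\{k,l\}=\emptyset$, then the sum of $X(\omega_{ij},\omega_{kl})$ over these pairs is $1$.

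Admissibility is inherited by subgraphs.

**Lemma 6.** *The form $X_D$ is admissible for every drawing $D$ in the plane.*

*Proof.* Perturbing the walks gives a drawing of $K_5$. The sum counts its independent crossings modulo 2, and their number is odd in every drawing of $K_5$ [vK33]. ∎

**Layouts.** A *tournament* on a set assigns $t(x,y)\in\mathbb Z_2$ to distinct elements so that $t(x,y)+t(y,x)=1$. We read $t(x,y)=1$ as "$x$ is before $y$". Linear orders are special tournaments.

**Definition 7.** A *layout* $(\tau,t)$ of $H$ consists of a tournament $\tau$ on $V$ and, for every vertex $x$, a tournament $t_x$ on the edges at $x$. Its *form* is the alternating form given for $e\ne f$ by
$$X(e,f)=\sum_{x\in e,\ y\in f,\ x\ne y}\tau(x,y)+\sum_{x\in e\cap f}t_x(e,f).$$
The layout is *linear* if all its tournaments are linear orders.

A linear layout orders the ends of all edges, first by $\tau$ and then by $t_x$. In this case $X(e,f)=1$ exactly when the ends of $e$ and $f$ interleave.

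**Lemma 8.** *(a) The form of a layout is admissible. (b) Adding an alternating form $B$ on $\mathbb Z_2^V$ to $\tau$ adds $B(\partial e,\partial f)$ to $X(e,f)$.*

*Proof.* Part (b) is immediate. For (a), extend $\tau$ bilinearly with zero diagonal. Vertex-disjoint walks satisfy $X(\omega,\omega')=\tau(\partial\omega,\partial\omega')$. For four distinct vertices,
$$\tau(a+b,c+d)+\tau(a+c,b+d)+\tau(a+d,b+c)=1,$$
because the terms containing $a$ cancel and the others form three opposite pairs. Now sum over the five quadruples. ∎

## 3 Tree Theorem and Sorting Theorem

Throughout Sects. 3 and 5, $O$ is a set of at most $N$ edges of $H$.

**Spanning trees.** Given a spanning tree $T$, let $P_e$ be the path in $T$ between the ends of an edge $e$. Put $X_T(e,f)=X(P_e,P_f)$. For a real function $\ell$ on edges, $\ell(P)$ denotes its sum over $P$.

**Theorem 9** (Tree theorem). *Let $H$ be connected, let $X$ be an admissible form living on $O$, and let $\ell\colon E\to\mathbb R_{\ge0}$ vanish outside $O$. Then there is a spanning tree $T$ such that $P_e\cap O=\emptyset$ for all $e\notin O$, and*
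$$|X_T|+\sum_{e\in E}\ell(P_e)\lesssim |X|+\ell(E).$$

**Sorting.** Let $t$ be a tournament on a set equipped with a *priority order*. We define a linear order $\mathrm{sort}(t)$ recursively. The element $g$ of highest priority is the *pivot*. The elements before $g$ in $t$ form the left part, and the other elements except $g$ form the right part. We sort both parts and put $g$ between them. Reversing $t$ reverses $\mathrm{sort}(t)$.

A *random priority order* on $E$ lists $E\setminus O$ first, in a fixed order, and then $O$ in a uniformly random order. Its restriction to a subset is of the same kind. If a set in the recursion has its pivot in $O$, then the set is contained in $O$. Given the earlier pivots, the priority order on such a set is uniform.

**Theorem 10** (Sorting theorem). *Let $(\tau,t)$ be a layout of $H$ whose form $X$ lives on $O$. Put $\rho_x=\mathrm{sort}(t_x)$, using one random priority order for all $x$. For each outcome we can choose a linear order $\tau'$ so that the form $X'$ of $(\tau',\rho)$ lives on $O$ and $\mathbb E|X'|\lesssim|X|$.*

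The proof has three ingredients, proved in Sect. 5.

**Lemma 11.** *Let two tournaments on a subset of $E$ differ on a single pair, contained in $O$. Sort them with the same random priority order. The results differ only on pairs in $O$, and on $O(\log N)$ pairs in expectation.*

**Proposition 12.** *In the setting of Theorem 10, let $H$ be connected and let $X$ vanish on adjacent pairs. For each outcome we can choose a tournament $\tau''$ so that the form of $(\tau'',\rho)$ lives on $O$ and has expected size $\lesssim|X|$.*

**Lemma 13.** *Let $H$ be connected, let the form $X$ of $(\tau,\rho)$ live on $O$, and let every $\rho_x$ be linear. Then there is a linear order $\tau'$ such that the form of $(\tau',\rho)$ lives on $O$ and has size $\lesssim|X|$.*

*Proof of Theorem 10.* We may assume that $H$ is connected, since the orders of its components can be concatenated. For every adjacent pair with $X(e,f)=1$, reverse this pair in $t_x$ at one common end $x$. We obtain a layout $(\tau,t^\circ)$ whose form is $X$ with the adjacent pairs removed. Proposition 12 gives a tournament $\tau''$ for the orders $\mathrm{sort}(t_x^\circ)$.

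Now replace these orders by $\rho_x$, and apply Lemma 11 once for each reversed pair. The form changes only on $O\times O$, and in $O(|X|\log N)$ entries in expectation. Lemma 13, applied to $(\tau'',\rho)$, finishes the proof. ∎

## 4 Proof of the Robust Hanani–Tutte Theorem

In this section we prove Theorem 2 from Theorems 9 and 10. We may assume that $G$ is connected.

**Systems of layouts.** Let $T$ be a spanning tree of $G$. The edges outside $T$ are *chords*, and a chord $e$ determines the cycle $C_e=e+P_e$.

For a vertex $v$ of $G$, we define a graph $H_v$. Its vertices are the edges of $G$ at $v$. Its edges are the chords $e$ with $v\in C_e$, and such a chord joins the two edges of $C_e$ at $v$. For an edge $g=uv$ of $G$, the edges at $g$ are the same in $H_u$ and in $H_v$: they are the chords $e$ with $g\in C_e$.

A *system* is a choice of a layout $(\tau_v,(t_{v,g})_g)$ of every $H_v$ such that $t_{u,g}$ is the reverse of $t_{v,g}$ whenever $g=uv$. We denote the forms of these layouts by $X_v$, extended by zero to all chords.

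**Lemma 14.** *Consider a system of linear layouts and a drawing $D$ of $G$ in which $\tau_v$ lists the edges at $v$ clockwise, for every $v$. Then distinct chords satisfy $\sum_vX_v(e,f)=\mathrm{cr}_D(C_e,C_f)$.*

*Proof.* Thicken the vertices to small disks and the edges to narrow bands. Draw each $C_e$ as a closed curve as follows. In the band of $g=uv$, the curves run in parallel and meet the disk of $v$ in the clockwise order $t_{v,g}$. They then meet the disk of $u$ in the reverse order, which is $t_{u,g}$. Inside the disks they are straight.

Modulo 2, the curves of $e$ and $f$ cross $\sum_vX_v(e,f)$ times in the disks and $\mathrm{cr}_D(C_e,C_f)$ times elsewhere. Two closed curves in the plane cross an even number of times. ∎

*Proof of Theorem 2.* Let $D$ be the given drawing and $X=X_D$. Let $O$ consist of the edges in the $k$ odd pairs. Apply Theorem 9, where $\ell(a)$ is the number of edges $b$ with $X(a,b)=1$. The form
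$$Y(e,f):=X(C_e,C_f)=X(e,f)+X(P_e,f)+X(e,P_f)+X_T(e,f)$$
on the chords lives on $O$, and $|Y|\lesssim k$.

First we construct a system. Start with any system as in Lemma 14, and add $\mathrm{cr}_D(g,h)$ to every $\tau_v(g,h)$. By Lemma 8(b), this cancels the contribution of the adjacent pairs to $\mathrm{cr}_D(C_e,C_f)$. Hence now $\sum_vX_v=Y$.

For distinct chords $e,f$, the value $X_v(e,f)$ can be nonzero only at vertices of $C_e\cap C_f$. This intersection is empty or a path in $T$. Let $g=uv$ be an edge of the path. Reversing the pair $\{e,f\}$ in both $t_{u,g}$ and $t_{v,g}$ changes $X_u$ and $X_v$ on this pair, and changes nothing else. By such moves we make $X_v(e,f)$ nonzero for at most one $v$. After doing so for all pairs, every $X_v$ lives on $O$ and $\sum_v|X_v|=|Y|$.

Next, sort all the tournaments $t_{v,g}$ with one random priority order on the chords. Sorting commutes with reversal, so we still have a system. Apply Theorem 10 to every $H_v$. For some outcome we obtain a system of linear layouts, with vertex orders $\tau'_v$, whose forms $X'_v$ live on $O$ and satisfy $\sum_v|X'_v|\lesssim k$.

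Finally, embed $T$ in the sphere, together with short initial pieces of the chords, with clockwise orders $\tau'_v$. The complement of a small neighbourhood of $T$ is a disk. Identify it with a round disk and complete the chords there by segments in general position. In the resulting drawing $D'$, the tree is free of crossings and two chords cross at most once. Lemma 14 gives
$$\mathrm{cr}_{D'}(e,f)=\mathrm{cr}_{D'}(C_e,C_f)=\sum_vX'_v(e,f).$$
Thus $D'$ has $\lesssim k$ crossings, all between edges of $O$. ∎

## 5 Redrawing after Sorting

Here we prove Lemma 11, Proposition 12 and Lemma 13, still assuming Theorem 9. A *module* of a tournament is a set $M$ such that every element outside $M$ is before all of $M$ or after all of $M$.

**Lemma 15.** *(a) Let a tournament $t$ be partitioned into modules. Each module $M$ is an interval of $\mathrm{sort}(t)$, ordered by $\mathrm{sort}(t|_M)$. The order of the modules is obtained by sorting the quotient tournament, where a module has the highest priority of its elements.*

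*(b) Let the elements have nonnegative weights of total $w_0>0$, and choose the pivot with probability proportional to its weight. Then the heavier part has expected weight at most $\frac{15}{16}w_0$.*

*Proof.* (a) Let the first pivot lie in $M$. No other module is split. The elements of $M$ in the left part form a module that is after everything else there. In the quotient, such an element ends up last and does not affect the order of the others. The right part is symmetric, and induction applies.

(b) Let $A$ be the set of elements whose left part weighs more than $\frac78w_0$. Each $g\in A$ together with its right part weighs less than $w_0/8$. Summing over $g\in A$ with weights gives $w(A)^2/2\le w(A)w_0/8$, so $w(A)\le w_0/4$. The same holds on the right. Hence both parts weigh at most $\frac78w_0$ with probability at least $\frac12$. ∎

Suppose that we follow one branch of the recursion, deciding only from the pivots seen so far. By (b), the expected total weight of the sets on the branch is $O(w_0)$. If the weights are integers and $w_0\le N$, the expected number of sets of positive weight on it is $O(\log N)$.

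*Proof of Lemma 11.* First compare the sortings of $S'\subseteq O$ and of $S'-b$, in the same tournament. They agree until $b$ becomes the pivot of a set $S''$. Given $S''$, this has probability $1/|S''|$ and affects at most $|S''|^2$ pairs. Summing along the branch of $b$, the two results differ on $O(|S'|)$ pairs in expectation.

Now let the two tournaments differ on $\{a,b\}$. The runs agree until $a$ or $b$ is the pivot of a set $S$ containing both. Then $S\subseteq O$, and only pairs in $S$ are affected. If the pivot is $a$, say, the only difference is the part that receives $b$. Fewer than $|S|$ pairs contain $b$, and by the previous paragraph $O(|S|)$ other pairs are affected in expectation.

Given $S\subseteq O$, its pivot is $a$ or $b$ with probability $2/|S|$. So each such set contributes $O(1)$, and there are $O(\log N)$ of them in expectation. ∎

*Proof of Proposition 12.* For $x\in V$, define a tournament on $V-x$ by
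$$\tau_x(y,z)=\tau(y,x)+\tau(x,z)+\tau(y,z).$$
Since $X$ vanishes on adjacent pairs, Definition 7 gives the following.

1. If $e=xy$ and $f=xz$ with $y\ne z$, then $t_x(e,f)=\tau_x(y,z)$.
2. On the edges between $x$ and $y$, the tournament $t_x$ is the reverse of $t_y$.
3. If $a=yz$ and $f=xh$ are independent, then $X(a,f)=\tau_x(y,h)+\tau_x(z,h)$.

By (1), the classes of parallel edges are modules of $t_x$. By Lemma 15(a), property (2) therefore holds for $\rho$ as well.

Fix $x$, and let $w(h)$ be the number of edges between $x$ and $h$. Give each neighbour $h$ of $x$ the highest priority of these edges, and put the non-neighbours last. Let $\prec$ be $\mathrm{sort}(\tau_x)$. By Lemma 15(a), it describes the order of the parallel classes in $\rho_x$. Define a bilinear form $U_x$ on $\mathbb Z_2^{V-x}$ by
$$U_x(y,h)=1\iff y\prec h\ \text{ and }\ \tau_x(h,y)=1.$$
Thus $U_x+U_x^*$ marks the pairs on which $\prec$ and $\tau_x$ disagree.

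Let $a=yz$ be an edge avoiding $x$. A neighbour $h$ of $x$ is *affected* by $a$ if $U_x(\partial a,h)=1$ or $U_x(h,\partial a)=1$. Let $A$ be the set of neighbours $h\notin\{y,z\}$ with $\tau_x(y,h)\ne\tau_x(z,h)$. By (3), $w(A)$ is the number of edges $f$ at $x$ with $X(a,f)=1$.

**Claim 12.1.** *If $h$ is affected, then $a$ and all edges $xh$ lie in $O$. The expected weight of the affected neighbours is $O(w(A)\log N)$.*

*Proof.* Let $h\notin A$ be affected. Then either $h$ lies strictly between $y$ and $z$ in $\prec$, or $h\in\{y,z\}$ and $\prec$ disagrees with $\tau_x$ on $\{y,z\}$.

Follow the branch containing those of $y,z$ that have not yet been pivots. Stop at a set $S$ if (i) its pivot is in $A$, or (ii) it contains no neighbour of $x$, or (iii) its pivot is the last of $y,z$. Before we stop, no third vertex separates $y$ from $z$.

Suppose that one of them, say $y$, becomes a pivot while $z$ is present. Then $\prec$ agrees with $\tau_x$ on $\{y,z\}$. Every later pivot $g\ne z$ at which we do not stop is a neighbour outside $A$, so it sends $z$ to the side facing $y$. It follows that the current set always contains every affected neighbour outside $A$.

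In case (ii) there is no such neighbour. In case (iii) there is none either: a neighbour ending up between $y$ and $z$ has been compared with both, so it belongs to $A$. Thus the affected neighbours lie in $A$, except in case (i), when they lie in $A\cup S$.

If $A=\emptyset$, nothing is affected. Otherwise $a\in O$ by (3). Call a neighbour *firm* if some edge outside $O$ joins it to $x$. No element of $A$ is firm, by (3). Firm neighbours have the highest priorities, so in case (i) the set $S$ contains none. This proves the first assertion.

Consider a set $S$ on the branch with $w(S)>0$ and no firm neighbour. We have $w(S)\le N$, and its pivot is distributed proportionally to $w$. So case (i) occurs at $S$ with probability at most $w(A)/w(S)$, and then it adds weight at most $w(S)$. There are $O(\log N)$ such sets in expectation. ∎

Let $\pi_x$ be the linear map that sends an edge $xy$ to $y$, and every edge avoiding $x$ to $0$. Define three forms on $H$:
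$$W(e,f)=\sum_xU_x(\pi_xe,\pi_xf),\qquad W_1(a,f)=\sum_{x\notin a}U_x(\partial a,\pi_xf),\qquad W_2(f,a)=\sum_{x\notin a}U_x(\pi_xf,\partial a).$$
By (1), and by (2) for both $t$ and $\rho$, the form of $(\tau,\rho)$ is $X+W+W^*$. The form $W$ may be large. By the claim, however, $W_1$ and $W_2$ live on $O$, and $s:=|X|+|W_1|+|W_2|$ has expectation $O(|X|\log N)$.

If $\partial C=0$, then $\pi_xC=\sum_{a\in C,\,x\notin a}\partial a$. Consequently,
$$W(C,\cdot)=W_1(C,\cdot)\quad\text{and}\quad W(\cdot,C)=W_2(\cdot,C)\qquad\text{whenever }\partial C=0.\tag{5.1}$$

Apply Theorem 9 to $X$, where $\ell(a)$ counts the nonzero entries in row $a$ of $W_1$ and of $W_2$. For the resulting paths $P_e$, the forms
$$Y_1(e,f)=W_1(e+P_e,f),\qquad Y_2(e,f)=W_2(P_e,f)$$
live on $O$ and have size $\lesssim s$. Apply Theorem 9 again, where now $\ell(f)$ counts the nonzero entries in column $f$ of $Y_2$. For the resulting paths $P'_f$, the form $Y_3(e,f)=Y_2(e,f+P'_f)$ also lives on $O$ and has size $\lesssim s$. Put $Y=Y_1+Y_3$. By (5.1),
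$$W(e,f)+W(P_e,P'_f)=W(e+P_e,f)+W(P_e,f+P'_f)=Y(e,f).$$

A path in a tree is the sum of the paths from its ends to a fixed root. Hence $W(P_e,P'_f)=B(\partial e,\partial f)$ for some bilinear form $B$ on $\mathbb Z_2^V$. Put $\tau''=\tau+B+B^*$. By Lemma 8(b), the form of $(\tau'',\rho)$ is $X+Y+Y^*$, which has the required properties. ∎

*Proof of Lemma 13.* Take $T$ from Theorem 9 with $\ell=0$, and root it. We order the subtree of each vertex $x$ recursively. First come the subtrees of the children whose edges precede the parent edge in $\rho_x$, in the reverse of $\rho_x$. Then comes $x$. Last come the subtrees of the other children, again in the reverse of $\rho_x$. For the root, the first group is empty.

By induction, no two edges of the subtree interleave, and none of them encloses the end of the parent edge. So we obtain a linear order $\tau'$ for which the form $X'$ of $(\tau',\rho)$ vanishes on $T\times T$. By Lemma 8(b), $(X+X')(e,f)$ depends only on $\partial e$ and $\partial f$. Therefore it equals $(X+X')(P_e,P_f)=X_T(e,f)$. Thus $X'=X+X_T$, and the lemma follows. ∎

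## 6 Rooted Trees in a Cluster

In a rooted spanning tree, $Q_u$ denotes the path from $u$ to the root. In this section, $X$ is an admissible form on $H$ and $p$ is a probability distribution on $V$ with full support. The vertices $u$ and $v$ are drawn from $p$, independently of each other and of the tree.

**Lemma 16.** *Suppose that a random walk starts at a vertex with distribution $p$, ends at a fixed vertex $r$, and traverses each edge $a$ in expectation $\varphi(a)$ times. Then there is a random spanning tree rooted at $r$ with*
$$\Pr[a\in Q_u]\le\varphi(a),\qquad \Pr[X(Q_u,Q_v)=1]\le2\sum_{X(a,b)=1}\varphi(a)\varphi(b).$$

*Proof.* The expected numbers of directed traversals form a flow with net outflow $p(x)>0$ at each $x\ne r$. Cancelling directed cycles gives an acyclic flow $\psi\le\varphi$, which has no outflow at $r$. Let each $x\ne r$ independently choose an outgoing edge with probability proportional to $\psi$. The chosen edges form a spanning tree. Induction along the acyclic order gives $\Pr[a\in Q_u]=\psi(a)$.

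Let $Q$ be the common part of $Q_u$ and $Q_v$, and write $Q_u=Q'_u+Q$ and $Q_v=Q'_v+Q$. Since $X(Q,Q)=0$,
$$X(Q_u,Q_v)=X(Q'_u,Q_v)+X(Q'_v,Q).$$
If this equals $1$, then a pair with $X(a,b)=1$ lies in $Q'_u\times Q_v$ or in $Q'_v\times Q_u$.

Revealing $Q_v$ reveals only the choices of its vertices. Given these, $Q'_u$ is distributed as an independent copy of $Q_u$ stopped upon reaching $Q_v$. Hence $\Pr[a\in Q'_u,\ b\in Q_v]\le\psi(a)\psi(b)$. The other case is symmetric. ∎

**Lemma 17.** *Let $\Pi$ be a random path whose two ends are independent with distribution $p$. Suppose that $\Pi$ uses each edge with probability at most $q$, where $q\ge1/N$. Then there is a random rooted spanning tree with*
$$\Pr[a\in Q_u]=O(q\log N)\ \text{ for all }a,\qquad\Pr[X(Q_u,Q_v)=1]=O(q^2\log^2N)\,|X|.$$

*Proof.* Draw $v_1,\dots,v_5$ independently from $p$. Given these, draw the walks $\omega_{ij}$ independently, each as $\Pi$ conditioned on its ends. For disjoint pairs of indices, the two walks are independent copies of $\Pi$. By admissibility, one of the 15 pairs of walks shares a vertex or has $X$-value $1$. So either $q^2|X|\ge\frac1{30}$, or two independent copies of $\Pi$ meet with probability at least $\frac1{30}$.

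In the first case, the second required bound is trivial. The first follows from Lemma 16, applied to $\Pi$ conditioned on its last vertex.

Assume the second case, and let $\nu$ be the distribution of $\Pi$. Repeatedly discard a path if the remaining paths that meet it have $\nu$-measure below $\frac1{120}$. This discards ordered meeting pairs of total measure at most $\frac1{60}$. The remaining meeting pairs thus have measure at least $\frac1{60}$. Let $\sigma$ be $\nu\times\nu$ conditioned on them. For each such pair, fix a common vertex $x(A,B)=x(B,A)$.

Give paths additional uniform labels in $[0,1]$, so that $\nu$ has no atoms. For a remaining path $A$, order the remaining paths $B$ that meet it by the position of $x(A,B)$ on $A$, breaking ties by labels. For $0\le j\le J:=\lceil\log N\rceil$, cut this order into $2^j$ intervals of equal measure, the *$j$-blocks* of $A$. Each has measure at least $2^{-j}/120$.

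We construct a walk. Draw an initial state $\xi=(A,B)$ from $\sigma$ and start at $r=x(A,B)$. For $j=J,J-1,\dots,0$, perform the following *step $j$*. In state $(A,B)$, draw $B'$ from $\nu$ conditioned on the $j$-block of $A$ containing $B$. Walk along $A$ to $x(A,B')$ and pass to the state $(B',A)$. Each step preserves $\sigma$.

Let $\varphi_j(a)$ be the probability, given $\xi$, that step $j$ uses the edge $a$. Under $\sigma$, the path $A$ contains $a$ with probability at most $60q$. Given $A$, the block of $B$ is uniform, and distinct $j$-blocks span edge-disjoint subpaths of $A$. Hence
$$\mathbb E\,\varphi_j(a)\le60\cdot2^{-j}q.$$
For $j<J$, the path followed in step $j$ was drawn from a $(j+1)$-block. Hence, for every $\xi$,
$$\varphi_j(a)\le240\cdot2^jq.$$
This holds for $j=J$ too, because $2^Jq\ge1$. Together, the two bounds give $\mathbb E\,\varphi_j(a)^2=O(q^2)$.

After step $0$, the first path of the state has conditional distribution at most $120\nu$. Walk along it to its first vertex, whose conditional distribution is at most $120p$. Then follow $\Pi$ conditioned to start there. Given $\xi$, each of these two segments uses $a$ with probability at most $120q$, and the final vertex has distribution exactly $p$.

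Given $\xi$, the reversed walk satisfies the assumptions of Lemma 16 with $\varphi(a)\le240q+\sum_j\varphi_j(a)$. We have $\mathbb E\,\varphi(a)^2=O(q^2\log^2N)$. Both bounds follow by averaging over $\xi$ and using the Cauchy–Schwarz inequality. ∎

## 7 Proof of the Tree Theorem

We use the following flow–cut theorem.

**Theorem 18** ([LLR95, AR98]). *Let nonnegative demands be given between pairs of vertices of an $n$-vertex graph. Suppose that the demand across each cut is at most the number of edges in it. Then all demands can be routed simultaneously by fractional flows with total load $O(\log n)$ on every edge.*

**Contraction.** Partition $V$ into *clusters*, each with a rooted spanning tree. For $e=uv$, put $R_e=Q_u+Q_v$. Let $H'$ arise by contracting the clusters, so that its edge set $E'$ consists of the edges between clusters. For $g\in E'$, let $\hat g=g+R_g$, a walk between two roots. Extend $g\mapsto\hat g$ linearly and put $X'(g,h)=X(\hat g,\hat h)$. Vertex-disjoint walks in $H'$ give vertex-disjoint walks in $H$, so $X'$ is admissible.

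A spanning tree $T'$ of $H'$, together with the trees of the clusters, forms a spanning tree $T$ of $H$. Let $P'_e$ denote the paths in $T'$, with $P'_e=0$ for $e\notin E'$. Then
$$P_e=R_e+\widehat{P'_e},\tag{7.1}$$
since both sides are subsets of $T$ with boundary $\partial e$.

*Proof of Theorem 9.* First contract the components of $(V,E\setminus O)$, using trees that avoid $O$. Then all $R_e$ avoid $O$. By (7.1), the condition on edges outside $O$ holds, and it suffices to prove the inequality for the contracted graph. So we may assume that $H$ has $m\le N$ edges. We proceed in rounds while $m\ge1$. Put
$$\Delta=\Lambda\log(4N),\qquad\beta=\frac1{4\log(4N)}.$$

**The clusters.** Given a partition, define $\mu(v)$ by counting each edge at $v$ once if it stays in the cluster of $v$, and $\Delta$ times otherwise. Start with a single cluster. As long as some cluster $C$ has a cut $(S,C\setminus S)$ with fewer than $\frac\beta\Delta\min(\mu(S),\mu(C\setminus S))$ edges, split it.

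Consider a split whose sides have weights $a\le b$ before it. The new clusters have weights at most $a+\beta a\le(a+b)/\sqrt2$ and $b+\beta a\le a+b$. In particular, all cluster weights stay in $[1,2m]$. For $\theta(x)=x\log(2x)$, we have
$$\theta(a+\beta a)+\theta(b+\beta a)\le\theta(a+b)+2\beta a\log(4m)-\frac a2\le\theta(a+b).$$
So $\sum_C\theta(\mu(C))$ never increases. At the end, $2\Delta|E'|\le\sum_C\mu(C)\le2m\log(4m)$, which gives
$$|E'|\le m/\Lambda.\tag{7.2}$$

**The trees.** In a final cluster $C$, let $p=\mu/\mu(C)$. The demands $\frac{\beta\mu(C)}{2\Delta}p(u)p(v)$ on ordered pairs satisfy the assumption of Theorem 18 in $H[C]$. Therefore Lemma 17 applies to $H[C]$ with $q=O(\Delta\log^2N/\mu(C))$. Choose the trees of the clusters independently by that lemma, and put
$$S_1=\sum_u\mu(u)\ell(Q_u),\qquad S_2=\sum_u\mu(u)\,\bigl|\{g\in E:X(Q_u,g)=1\}\bigr|,\qquad S_3=\sum_{X(Q_u,Q_v)=1}\mu(u)\mu(v).$$
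For a suitable $K=O(\log^3N)$, every edge $a$ satisfies $\sum_u\mu(u)\Pr[a\in Q_u]\le K\Delta$, and
$$\mathbb ES_1\le K\Delta\,\ell(E),\qquad\mathbb ES_2\le K\Delta|X|,\qquad\mathbb ES_3\le K^2\Delta^2|X|.$$
For $S_3$ we use independence when $u$ and $v$ lie in different clusters, and the second bound of Lemma 17 otherwise.

Let $\Phi=\Delta|X|+\ell(E)$. Fix an outcome with
$$S_1/\Delta+4S_2+3S_3/\Delta\le8K^2\Phi.\tag{7.3}$$

**The recursion.** For $g\in E'$, put
$$\ell'(g)=\ell(\hat g)+2\bigl|\{e\in E:X(R_e,\hat g)=1\}\bigr|.$$
A vertex $u$ meets at most $\mu(u)$ edges of $E$ and at most $\mu(u)/\Delta$ edges of $E'$. Hence
$$|X'|\le|X|+2S_2/\Delta+S_3/\Delta^2,\qquad\ell'(E')\le\ell(E)+S_1/\Delta+2S_2+2S_3/\Delta.$$
With $L=9K^2$, inequality (7.3) gives $\Delta|X'|+\ell'(E')\le L\Phi$. Substituting (7.1) into both arguments of $X$, we also obtain
$$|X_T|+\sum_{e\in E}\ell(P_e)\le S_1+S_3+|X'_{T'}|+\sum_{e\in E'}\ell'(P'_e),$$
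where $S_1+S_3\le L\Delta\Phi$ by (7.3).

We continue with $(H',X',\ell')$. By (7.2), no edge is left after $h\le1+\sqrt{\log N/\log\log N}$ rounds. For the resulting tree, the left-hand side is at most $hL^h\Delta^2(|X|+\ell(E))$. Since $L=O(\log^6N)$, we have $hL^h\Delta^2\le\Lambda^{O(1)}$. ∎

## 8 Adjacent Crossings on the Projective Plane

It remains to prove Theorem 4. In a weighted graph, a crossing *costs* the product of the weights of its two edges.

**The graph.** Let $M$ be the following weighted multigraph on the vertices $a,b,q,r$. It has a cycle $Z=aqbr$ with edges of weight 7, further edges $\alpha=aq$ and $\beta=bq$ of weight 3, and edges $e=ab$, $f_1=qr$, $f_2=qr$ of weight 1. We prescribe the cyclic orders
$$(qa,\beta,\alpha,qb,f_1,f_2)\ \text{ at }q,\qquad(ra,f_1,rb,f_2)\ \text{ at }r.$$

Replace each of $q$ and $r$ by a cylindrical grid of six concentric $d$-cycles, where $d$ is its degree. Give the grid edges weight 7, and attach the $d$ old edges to the outermost cycle in the prescribed order. Finally, replace every edge of weight $w>1$ by $w$ paths of length two. The result is a simple graph $G$.

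*Proof of Theorem 4.* Draw $Z$ as a one-sided curve. Cutting along it leaves a disk with two copies of each vertex on its boundary. In accordance with the prescribed orders, arrange the copies of $a,b$ and the edge ends at $q,r$ as
$$a_1,\ \beta,\ \alpha,\ b_1,\ f_2,\ a_2,\ f_2,\ f_1,\ b_2,\ f_1.\tag{8.1}$$
Draw the five remaining edges as segments, with $\alpha$ ending at $a_2$, $\beta$ ending at $b_2$, and $e=a_1b_1$. The crossing pairs are $\alpha f_2$, $\beta f_1$, $e\alpha$ and $e\beta$.

Expand this to a drawing of $G$, placing the subdivision vertices of $\alpha$ and $\beta$ next to the grid of $q$. Then $e$ crosses only adjacent edges, and there are six other crossings.

Now suppose that $G$ has a drawing with at most six crossings. For each weighted edge, keep one of its paths uniformly at random, and remove self-crossings. The expected cost is at most 6, so some choice costs at most 6. In it, all edges of weight 7 are free of crossings.

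Each grid contains two disjoint subgrids of three consecutive cycles. There are no two disjoint noncontractible cycles on $\mathbb RP^2$, so one of the subgrids has only contractible cycles and hence lies in a disk. It is 3-connected, so its middle cycle separates its other two cycles.

The part of the graph beyond this middle cycle is connected, and thus lies on one side of it. Collapse the other side, together with the cycle, to a point, and delete the edges of the remaining concentric cycles. If this produces a sphere, add a crosscap away from the drawing. After treating both grids, we have a drawing of $M$ of cost at most 6, with the prescribed cyclic orders up to reversal.

The cycle $Z$ is free of crossings. It cannot be two-sided: it would then separate the surface, whereas $f_1$ and $f_2$ leave it on the same side at $q$ and on different sides at $r$. Cutting along $Z$ therefore gives the disk (8.1), possibly with the ends of $f_1$ and $f_2$ at $r$ exchanged.

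Consider the four points $a_1,a_2,b_1,b_2$ and the ends of $\alpha,\beta$ at $q$. One of $f_1,f_2$ separates $a_2$ from the other five of these points, and the other separates $b_2$ from the other five.

If $\alpha$ ends at $a_1$ or $\beta$ ends at $b_1$, then $\alpha$ crosses $\beta$, at cost 9. So they end at $a_2$ and $b_2$, and their crossings with $f_1,f_2$ already cost 6. But $e$ crosses $\alpha$ if it joins $a_1$ to $b_1$, and it crosses $f_1$ or $f_2$ otherwise. The total cost is at least 7, a contradiction. ∎
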